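\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathbb D}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\eps}{\epsilon}
\newcommand{\Ent}{\operatorname{Ent}}\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title[LDP for the ZRP with general rates]{Matching Large Deviation Bounds for Zero-Range Processes with General Jump Rates}
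\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a full dynamical large deviation principle for the symmetric zero-range process on $\Z^d$, $d\ge1$, for every jump rate whose partition function is entire. No monotonicity, Lipschitz, upper growth or spectral gap condition is imposed. For $d\ge2$ the hypothesis is sharp: whenever it fails, condensates can freeze, and the usual rate function is wrong even on smooth paths. For $d=1$ we also prove the full principle, on measure-valued paths, for every rate with a finite positive limit. This includes the constant rate and the standard condensing rates.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction \& Main Results}

Let $\lambda:\N\to[0,\infty)$ satisfy $\lambda(0)=0<\lambda(k)$ for $k\ge1$. The symmetric zero-range process with jump rate $\lambda$ has the formal generator
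\begin{equation}\label{gen}
LF(\eta)=\sum_{x\in\Z^d}\sum_{y\sim x}\lambda(\eta(x))\big(F(\eta-1_x+1_y)-F(\eta)\big),\qquad\eta\in\N^{\Z^d}.
\end{equation}
Its empirical density $\pi^N_t=N^{-d}\sum_x\eta_{N^2t}(x)\delta_{x/N}$ is expected to follow a diffusion equation $\partial_t\rho=\Delta\Phi(\rho)$. With probability roughly $\exp(-N^d\|g\|_2^2/4)$ it should instead follow the \emph{skeleton equation}
\begin{equation}\label{sk}
\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot(\Phi^{1/2}(\rho)g).
\end{equation}
We ask for which rates $\lambda$ this prediction is correct.

For Lipschitz rates, upper bounds and lower bounds on smooth paths go back to \cite{BKL,KL}. Fehrman and Gess \cite{FG} matched the two bounds on the torus, for convex or concave $\Phi^{1/2}$, by proving uniqueness for \eqref{sk}. The closest result to ours is due to Fehrman, Gess and Heydecker \cite{FGH}. They obtain the full principle on $\Z^d$ when $\lambda$ is Lipschitz, nondecreasing, and satisfies $\lambda(k+k_0)\ge\lambda(k)+\delta$ for some $k_0$ and $\delta>0$. Seo and Tsunoda \cite{ST} observe, on the one-dimensional torus, that monotonicity can be relaxed. The hypotheses of both papers force $\lambda(k)\asymp k$. For $\lambda(k)=k^\alpha$, $\alpha>1$, Gess and Heydecker \cite{GH1,GH2} prove a large deviation principle in a different limit, where the particle size also vanishes. For condensing rates, the hydrodynamic limit is known for smooth subcritical data \cite{Sta}, and closing the equation for general data is left open in \cite{LS}. Three difficulties must be overcome to go beyond these results.

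\medskip\noindent
The first is the superexponential estimate. If $\lambda$ grows quickly, then $\lambda(\eta(x))$ has no exponential moments, and its uniform integrability must come from the Dirichlet form. This is the central problem of \cite{GH2}, where it is treated by a multiscale argument that uses the vanishing particle size. Our argument has a single scale. The Dirichlet form of a density $f$ is, up to a constant, the mean of the discrete Dirichlet energy of $x\mapsto\sqrt{f(\eta+1_x)}$. We apply the Poincar\'e inequality to this function \emph{for each fixed $\eta$}, so the sets on which we compare its values may depend on $\eta$. This gives uniform integrability for every rate. It also gives local equilibrium directly in small macroscopic boxes, without one-block or two-block estimates.

\medskip\noindent
The second is uniqueness for \eqref{sk}. In \cite{FG,FGH}, weak solutions are renormalised by mollifying $\rho$ in space, and the commutators are controlled by convexity or by a form of concavity. We mollify $\Phi(\rho)$ in time instead. An exact identity for the Fisher information of the mollification, \eqref{fisherid}, then gives the chain rule with no condition on the growth or shape of $\Phi$.

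\medskip\noindent
The third arises for bounded rates, where a macroscopic mass can occupy one site at finite cost. The outcome depends on whether points have positive capacity. For $d=1$ a condensate forces the surrounding fugacity to be critical, and the equation closes. For $d\ge2$ it need not affect its surroundings on the macroscopic scale, and the prediction fails.

\medskip\noindent\emph{Hypotheses on the jump rate.}
Write $\lambda(k)!=\lambda(1)\cdots\lambda(k)$ and
\[
Z(\phi)=\sum_{k\ge0}\frac{\phi^k}{\lambda(k)!},\qquad m_\phi(k)=\frac{\phi^k}{Z(\phi)\lambda(k)!},\qquad\phi_c=\liminf_{k\to\infty}(\lambda(k)!)^{1/k}.
\]
We always suppose that $\phi_c>0$, so that equilibrium measures exist. Let $R(\phi)$ be the mean of $m_\phi$ and let $\rho_c=R(\phi_c-)$. Set $\Phi=R^{-1}$ on $[0,\rho_c)$ and $\Phi=\phi_c$ on $[\rho_c,\infty)$. We consider two alternative hypotheses.
\begin{enumerate}[label=\textbf{(H\arabic*)}]
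\item $d\ge1$ and $\phi_c=\infty$, that is, $Z$ is entire.
\item $d=1$ and $\lambda(k)$ converges to a limit in $(0,\infty)$, which is then $\phi_c$.
\end{enumerate}
Hypothesis (H1) holds whenever $\lambda(k)\to\infty$, for instance for $k^\alpha$ with any $\alpha>0$, for $\log(1+k)$ and for $e^k$. It even allows $\liminf\lambda=0$. Hypothesis (H2) covers $\lambda(k)=1_{k\ge1}$ and the rates $1+b/k$ of \cite{Eva}, for which $\rho_c<\infty$ if $b>2$.

Fix $T>0$ and $\gamma\in(0,\rho_c)$. Put $\phi_*=\Phi(\gamma)$, $\nu=m_{\phi_*}^{\otimes\Z^d}$ and $\theta_c=\log(\phi_c/\phi_*)\in(0,\infty]$. Let $\DD$ be the Skorokhod space of paths on $[0,T]$ in the nonnegative Radon measures on $\R^d$ with the vague topology. For $\pi\in\DD$ we write throughout
\[
\pi_t=\rho_t\,dx+\pi^s_t\quad\text{(Lebesgue decomposition)},\qquad\phi=\Phi(\rho),\qquad u=\phi^{1/2}.
\]

\begin{definition}[Weak Solutions]\label{weak}
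A continuous path $\pi\in\DD$ is a weak solution with control $g\in L^2([0,T]\times\R^d;\R^d)$ if the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\phi\in L^1_{\rm loc}([0,T]\times\R^d)$ and $\nabla u\in L^2([0,T]\times\R^d)$.
\item For all $G\in C_c^\infty(\R^d)$ and $t\le T$, $\ \la G,\pi_t-\pi_0\ra=\int_0^t\!\int(\phi\Delta G+ug\cdot\nabla G)$.
\item Under (H1), $\pi_t^s=0$ for all $t$. Under (H2), for almost every $t$ the continuous version of $\phi_t$ equals $\phi_c$ on the support of $\pi^s_t$.
\end{enumerate}
\end{definition}

\begin{definition}[Rate Function]
Let $h(r)=\int_\gamma^r\log(\Phi(s)/\phi_*)\,ds$. With $\infty\cdot0=0$ and $\inf\emptyset=\infty$, set $\cH(\pi_0)=\int h(\rho_0)\,dx+\theta_c\pi_0^s(\R^d)$ and
\begin{equation}\label{rate}
\cI(\pi)=\cH(\pi_0)+\tfrac14\inf\big\{\|g\|_2^2:\pi\text{ is a weak solution with control }g\big\}.
\end{equation}
\end{definition}

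Under (H1) this is the rate function of \cite{FGH}, except that the factor in front of the infimum is written there as $\frac12$. For the normalisations \eqref{gen} and \eqref{sk} the factor is $\frac14$. In the following theorems the process starts from $\nu$. Its construction on $\Z^d$ is given in Section \ref{prelim}.

\begin{theorem}\label{main}
Assume (H1) or (H2). Then $\cI$ has compact sublevel sets, and for all open $\mathcal U\subset\DD$ and closed $\mathcal A\subset\DD$,
\[
\liminf_NN^{-d}\log\PP(\pi^N\in\mathcal U)\ge-\inf_{\mathcal U}\cI,\qquad
\limsup_NN^{-d}\log\PP(\pi^N\in\mathcal A)\le-\inf_{\mathcal A}\cI.
\]
\end{theorem}

\begin{theorem}\label{frozen}
Let $d\ge2$ and $\phi_c<\infty$. For every finite measure $\sigma\ge0$ and every neighbourhood $\mathcal U$ of the constant path $\gamma\,dx+\sigma$,
\begin{equation}\label{frozenbd}
\limsup_NN^{-d}\log\PP(\pi^N\in\mathcal U)\ge-\theta_c\,\sigma(\R^d).
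\end{equation}
Consequently, $\pi^N$ satisfies no large deviation principle whose rate function agrees with \eqref{rate} on smooth, time-independent profiles with values in $(0,\rho_c)$. The same conclusions hold for $d=1$ if $\lambda(k)=k^{-2}$ when $k$ is a power of $2$ and $\lambda(k)=1$ for all other $k\ge1$.
\end{theorem}

Thus, for $d\ge2$, the prediction is correct \emph{if and only if} $Z$ is entire. For $d=1$ it is correct for every rate with a limit in $(0,\infty]$, and this assumption cannot simply be dropped. We do not identify the true rate function in the setting of Theorem \ref{frozen}. As a by-product we obtain hydrodynamic limits, including the supercritical condensing case in $d=1$ (Corollary \ref{hydro}).

Sections \ref{prelim}--\ref{lower} are probabilistic. They give the upper bound, and show that each control has \emph{some} weak solution satisfying the lower bound. Section \ref{unique} proves uniqueness under (H1). Section \ref{equiv} replaces uniqueness by an approximation argument under (H2), and concludes the proof of Theorem \ref{main}. Theorem \ref{frozen} is proved in Section \ref{secfrozen}.

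\section{Preliminaries}\label{prelim}

\subsection{The Zero-Range Process}
We have $R'(\phi)=\Var(m_\phi)/\phi$ and $R'(0)=1/\lambda(1)$, so $\Phi$ is smooth with $\Phi'>0$ on $[0,\rho_c)$. Under (H1), $m_\phi(k)\to0$ as $\phi\to\infty$ for each $k$, so $\rho_c=\infty$. Under (H2), $m_\phi(k+1)\ge\phi\,m_\phi(k)/\sup\lambda$. Hence $\Var(m_\phi)\ge\frac12(1-\max_km_\phi(k))\ge c\phi$, and $\Phi$ is bounded and Lipschitz.

The function $h$ is the Legendre transform of $\Gamma(\theta)=\log(Z(\phi_*e^\theta)/Z(\phi_*))$. By convex duality for integral functionals \cite{Roc},
\begin{equation}\label{dual}
\cH(\mu)=\sup\Big\{\la G,\mu\ra-\int\Gamma(G)\,dx:\ G\in C_c(\R^d),\ \sup G<\theta_c\Big\}.
\end{equation}

Start from $\nu$ and allow only the jumps inside $[-L,L]^d$. Given its initial state, this process is a finite Markov chain, and $\nu$ is reversible for it. The coordinate $\eta(x)$ changes at rate at most $2d\sum_{|y-x|\le1}\lambda(\eta(y))$, which is $\nu$-integrable. Stationarity and Aldous' criterion therefore give tightness as $L\to\infty$. By the process on $\Z^d$ we mean \emph{any} limit point. For Lipschitz $\lambda$, the basic coupling shows that the only limit point is the usual process \cite{And}. For other rates we neither need nor claim uniqueness; see \cite{AAJ} for constructions with superlinear rates.

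Given a limit point, choose $L_N$ with $L_N/N\to\infty$ such that the laws of $\pi^N$ on $[-L_N,L_N]^d$ and on $\Z^d$ are within Prokhorov distance $\exp(-N^{d+1})$. The two sequences are then exponentially equivalent, so they satisfy the same large deviation principles with good rate function \cite[Theorem 4.2.13]{DZ}, and the same bounds \eqref{frozenbd}. \emph{From now on, $\eta_t$ is the process on $[-L_N,L_N]^d$, accelerated by $N^2$, where $L_N/N\to\infty$ is arbitrary.}

Let $f$ be a finitely supported probability density, with respect to $\nu$, on the configurations of this box. Write $\E_f$ for expectation under $f\nu$, and put $U_x(\eta)=(\phi_*f(\eta+1_x))^{1/2}$. Since $\lambda(k+1)m_{\phi_*}(k+1)=\phi_*m_{\phi_*}(k)$,
\begin{gather}
\E_f\big[\lambda(\eta(x))F(\eta-1_x)\big]=\E_\nu[U_x^2F],\label{cov}\\
\cE(f):=N^{2-d}\,\E_\nu\big[\sqrt f(-L)\sqrt f\,\big]=N^{2-d}\sum_{\text{edges }\{x,y\}}\E_\nu\big[(U_x-U_y)^2\big].\label{dir}
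\end{gather}
The Feynman--Kac inequality \cite[Appendix 1, Lemma 7.2]{KL}, applied for each value of the particle number, gives
\begin{equation}\label{FK}
N^{-d}\log\E\exp\Big(N^d\int_0^TV_t(\eta_t)\,dt\Big)\le\int_0^T\sup_f\{\E_fV_t-\cE(f)\}\,dt.
\end{equation}
Call events $A_N$ \emph{$z$-negligible} if $\limsup_NN^{-d}\log\PP(A_N)\le-z$. We shall mostly use \eqref{FK} in the following form:
\begin{equation}\label{FK2}
\begin{gathered}
\text{if }\E_fV\le\alpha(1+\cE(f))\text{ for all }f\text{ and all large }N,\\
\text{then }\Big\{\int_0^TV(\eta_t)\,dt>\delta\Big\}\text{ is }(\delta/\alpha-T)\text{-negligible}.
\end{gathered}
\end{equation}
We also use the entropy inequality
\begin{equation}\label{entineq}
\Q(A)\log(1/\PP(A))\le\Ent(\Q|\PP)+\log2.
\end{equation}

\subsection{Topologies and Notation}
Define the empirical jump rate $\Lambda^N_t=N^{-d}\sum_x\lambda(\eta_t(x))\delta_{x/N}$, and set $\Lambda^N=\Lambda_t^N\,dt$. The pair $\omega^N=(\pi^N,\Lambda^N)$ takes values in the Polish space $\DD\times\mathcal M_T$. Here $\mathcal M_T$ consists of the nonnegative Radon measures on $[0,T]\times\R^d$, with the vague topology.

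The letter $K$ denotes a compact cube and $K_T=[0,T]\times K$. We write $K'$ for a sufficiently large cube depending only on $K$, which may change from line to line. For a measure $\mu$ and $\eps\le1$, let $\mu^\eps(y)=\eps^{-d}\mu(y+[0,\eps)^d)$. The same convolution acts on $\mathcal M_T$ in the space variable. If $\pi_n\to\pi$ in $\DD$, then $\pi_n^\eps\to\pi^\eps$ for almost every $(t,y)$. Hence $\pi\mapsto\Psi(\pi^\eps)\in L^1(K_T)$ is continuous for bounded continuous $\Psi$. Also $\pi^\eps\to\rho$ almost everywhere as $\eps\to0$.

Finally, $\kappa$ is the probability density proportional to $\exp(-\sqrt{1+|x|^2})$, and $\kappa_\eps=\eps^{-d}\kappa(\cdot/\eps)$. Note that $|\nabla\kappa|\le\kappa$.

\section{Superexponential Estimate for General Rates}

Under (H1) let $\lambda_M(k)=\lambda(k)1_{k\le M}$ and $\Phi_M(r)=\sum_k\lambda_M(k)m_{\Phi(r)}(k)$. Under (H2) let $\lambda_M=\lambda$ and $\Phi_M=\Phi$. In both cases $\Phi_M$ is continuous with a finite limit at infinity, and $\Phi_M\uparrow\Phi$.

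\begin{theorem}\label{supex}
Assume (H1) or (H2). For all $K$ and $\delta,z>0$, if $M$ is large enough and $\eps\le\eps_0(M)$, then the event
$\{\|\Lambda^{N,\eps}-\Phi_M(\pi^{N,\eps})\|_{L^1(K_T)}>\delta\}$ is $z$-negligible.
\end{theorem}

The proof takes four lemmas. The first two hold for every rate.

\begin{lemma}\label{mass}
If $G\in C_c(\R^d)$ and $\sup G<\theta_c$, then $\{\sup_{t\le T}\la G,\pi_t^N\ra>z+\int\Gamma(G)\}$ is $z$-negligible. In particular, $\{\sup_t\pi^N_t(K)>a\}$ is $z$-negligible for large $a$.
\end{lemma}

\begin{proof}
Let $A$ be the set of configurations with $\la G,\pi^N\ra>z+\int\Gamma(G)$. To visit $A$, the process must start there, or enter it through one of $O(N^d)$ oriented edges $(x,y)$. By stationarity and \eqref{cov}, the expected number of jumps from $x$ to $y$ that land in $A$ is $N^2T\phi_*\,\nu(\eta+1_y\in A)$. One extra particle changes $\la G,\pi^N\ra$ by $O(N^{-d})$. The exponential Chebyshev inequality therefore bounds both $\nu(A)$ and $\nu(\eta+1_y\in A)$ by $e^{-(z+o(1))N^d}$.
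\end{proof}

For $y\in\R^d$ let $B_y=\{x\in\Z^d:x/N\in y+[0,\eps)^d\}$, and let $p^y=|B_y|^{-1}\sum_{x\in B_y}\delta_{\eta(x)}$. For a law $p$ on $\N$ we write $p_k$ for its weights and $p(F)=\sum_kp_kF(k)$, and we set $\iota(k)=k$. Then $\Lambda^{N,\eps}(y)$ and $\pi^{N,\eps}(y)$ are equal to $p^y(\lambda)$ and $p^y(\iota)$ multiplied by $|B_y|/(\eps N)^d$. This factor tends to $1$ uniformly in $y$.

Let $\Var_yU$ be the variance of $x\mapsto U_x(\eta)$ under the uniform measure on $B_y$, with $\eta$ fixed. The Poincar\'e constant of $B_y$ is at most $C(\eps N)^2$, and each edge lies in $B_y$ for a set of $y$ of measure at most $\eps^d$. Hence \eqref{dir} gives
\begin{equation}\label{poinc}
\int_{K'}\E_\nu[\Var_yU]\,dy\le C\eps^2\cE(f).
\end{equation}

\begin{lemma}[Uniform Integrability]\label{UI}
For all $K$ and $\delta,z>0$, and all large $M$, the event
\[
\int_0^TN^{-d}\sum_{x\in NK}\lambda(\eta_t(x))1_{\eta_t(x)>M}\,dt>\delta
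\]
is $z$-negligible. In particular, $\{\Lambda^N(K_T)>A\}$ is $z$-negligible for large $A$.
\end{lemma}

\begin{proof}
For integers $b\ge1$ and $M\ge2b$, set $V=\int_{K'}1\{p^y(\iota)\le b\}\,p^y(\lambda1_{>M})\,dy$. Fix $y$ and $\eta$ with $p^y(\iota)\le b$, and let
\[
A_1=\{x\in B_y:\eta(x)\ge M\},\qquad A_0=\{x\in B_y:\eta(x)<2b\}.
\]
By Markov's inequality, $|A_1|/|A_0|\le2b/M\le1$. Let $\bar U$ be the mean of $U$ on $B_y$ and let $P=|B_y|\Var_yU$. Then $\sum_{A_1}U_x^2\le2P+2|A_1|\bar U^2$ and $|A_0|\bar U^2\le2P+2\sum_{A_0}U_x^2$. Therefore
\[
\sum_{x\in A_1}U_x^2\le6P+\frac{8b}M\sum_{x\in A_0}U_x^2.
\]
Integrate over $\{p^y(\iota)\le b\}$ with respect to $\nu$, and apply \eqref{cov} on both sides. With \eqref{poinc} we obtain
\[
\E_fV\le C\eps^2\cE(f)+\frac{8b|K'|}M\max_{k\le2b}\lambda(k).
\]
First choose $\eps$ so that $\delta/(2C\eps^2)-T\ge z$. Next, by Lemma \ref{mass}, choose $b$ so that $p_t^y(\iota)\le b$ for all $t$ and all $y\in K'$, outside a $z$-negligible event. Finally choose $M$ so that the last term above is at most $C\eps^2$. Outside that event the quantity in the lemma is at most $2\int_0^TV(\eta_t)\,dt$, and \eqref{FK2} applies.
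\end{proof}

We measure the distance of a law $p$ from the family $(m_\phi)$ by
\[
D_{k,l}(p)=\lambda(k+1)p_{k+1}p_l-\lambda(l+1)p_{l+1}p_k,\qquad
D_\infty(p)=p\big((\iota-1)\lambda\big)-p(\lambda)p(\iota).
\]
The second quantity detects condensates, and is used only under (H2).

\begin{lemma}[Local Equilibrium]\label{loceq}
For all $K,k,l$ and $\delta,z>0$, and all small $\eps$, the event $\{\int_{K_T}D_{k,l}(p^y_t)^2>\delta\}$ is $z$-negligible. Under (H2), so is $\{\int_{K_T}|D_\infty(p_t^y)|>\delta\}$.
\end{lemma}

\begin{proof}
Write $B=B_y$. For any functions $F_{x,x'}$, \eqref{cov} gives
\begin{equation}\label{swap}
\begin{split}
\frac1{|B|^2}\sum_{x,x'\in B}\E_f\big[\lambda(\eta(x))F_{x,x'}(\eta-1_x)&-\lambda(\eta(x'))F_{x,x'}(\eta-1_{x'})\big]\\
&=\frac1{|B|^2}\sum_{x,x'\in B}\E_\nu\big[(U_x^2-U_{x'}^2)F_{x,x'}\big].
\end{split}
\end{equation}
Take $F_{x,x'}=1\{\eta(x)=k,\eta(x')=l\}D_{k,l}(p^y)$. The function $D_{k,l}(p^y)$ is bounded, and changes by $O(1/|B|)$ when a particle is removed. So the left side of \eqref{swap} is $\E_f[D_{k,l}(p^y)^2]+O(1/|B|)$. By \eqref{cov}, $\E_\nu[U_x^21_{\eta(x)=k}]\le\lambda(k+1)$, and likewise for $x'$ and $l$. By Cauchy--Schwarz, the right side is then at most $C(\E_\nu\Var_yU)^{1/2}$. Using \eqref{poinc}, for large $N$,
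\[
\E_f\int_KD_{k,l}(p^y)^2\,dy\le C\eps(1+\cE(f)),
\]
where $C$ does not depend on $\eps$. The first claim follows from \eqref{FK2}.

Now assume (H2). Let $\Sigma=\sum_{x\in NK'}\eta(x)$, and choose $a$ so that $\{\sup_t\Sigma(\eta_t)>aN\}$ is $z$-negligible. Take $F_{x,x'}=\eta(x)\tanh(D_\infty(p^y))1\{\Sigma+1\le aN\}$. Since $\lambda$ converges, the increments of $(k-1)\lambda(k)$ are $o(k)$. Thus, on $\{\Sigma\le aN\}$, removing a particle changes $D_\infty(p^y)$ by $o(1)$, uniformly as $N\to\infty$ with $\eps$ fixed. The left side of \eqref{swap} is therefore
\[
\E_f\big[1\{\Sigma\le aN\}\,D_\infty(p^y)\tanh D_\infty(p^y)\big]+o(1).
\]
As $\int_Kp^y(\iota)\,dy\le2\Sigma/N$, the integral of the right side over $y\in K$ is at most $2a\,\E_\nu\max|U_x^2-U_{x'}^2|$. The maximum is over $x,x'\in NK'$ with $|x-x'|\le\eps N$. Because $d=1$, summation along edges gives $\E_\nu\max(U_x-U_{x'})^2\le\eps\cE(f)$. Together with $\E_\nu U_x^2\le\sup\lambda$, it also gives $\E_\nu\max U_x^2\le C(1+\cE(f))$. The integrated right side is thus at most $Ca\sqrt\eps(1+\cE(f))$. We conclude by \eqref{FK2}, since $|D|\le\alpha+C_\alpha D\tanh D$ for every $\alpha>0$.
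\end{proof}

Let $w(k)=-\frac12\log m_{\phi_*}(k)\ge0$. Under either hypothesis, $w(k)/k\to\theta_c/2$ and $m_{\phi_*}(e^w)<\infty$.

\begin{lemma}\label{stab}
For all $M$ and $\alpha>0$ there is $n$ such that, for every finitely supported law $p$,
\[
|p(\lambda_M)-\Phi_M(p(\iota))|\le\alpha(1+p(w))+n\sum_{k,l\le n}D_{k,l}(p)^2+n|D_\infty(p)|.
\]
Under (H1) the last term is omitted.
\end{lemma}

\begin{proof}
Suppose that $p^n$ violates the inequality for each $n$. The left side is bounded. Hence $p^n(w)$ is bounded, every $D_{k,l}(p^n)$ tends to zero, and under (H2) so does $D_\infty(p^n)$. Along a subsequence, $p^n$ converges weakly to a law $p$ with finite mean $r$, and $p^n(\iota)\to r+e$ for some $e\ge0$.

Choose $l$ with $p_l>0$ and set $\phi=\lambda(l+1)p_{l+1}/p_l$. As $D_{k,l}(p)=0$, we have $\lambda(k+1)p_{k+1}=\phi p_k$ for all $k$. So $p=m_\phi$, $\phi=\Phi(r)$, and $p^n(\lambda_M)\to\Phi_M(r)$.

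Under (H1), $w$ is superlinear, so $e=0$. Under (H2), $(k-1)\lambda(k)=\phi_ck+o(k)$, so $D_\infty(p^n)\to(\phi_c-\phi)e$, and either $e=0$ or $\phi=\phi_c$. In each case $\Phi_M(r+e)=\Phi_M(r)$. The left side therefore tends to zero, although it exceeds $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{supex}]
By Jensen's inequality in time and stationarity,
\[
\E\exp\Big(T^{-1}\int_0^T\sum_{x\in NK'}w(\eta_t(x))\,dt\Big)\le e^{CN^d}.
\]
So $\{\int_{K_T}(1+p_t^y(w))>A\}$ is $z$-negligible for some $A$ independent of $\eps$. For large $M$, Lemma \ref{UI} allows us to replace $\lambda$ by $\lambda_M$ in $\Lambda^{N,\eps}$, with error at most $\delta/4$. Apply Lemma \ref{stab} with $\alpha=\delta/(4A)$, and then Lemma \ref{loceq} to the finitely many remaining terms. The factors $|B_y|/(\eps N)^d$ contribute $o(1)$, because $\lambda_M$ is bounded and $\Phi_M$ is continuous on $[0,\infty]$.
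\end{proof}

\section{Entropy Dissipation and the Upper Bound}

\begin{lemma}\label{tight}
For every rate, $\omega^N$ is exponentially tight. Moreover, for $G\in C_c^\infty(\R^d)$ and $\delta,z>0$, the event $\{\sup_{|t-s|\le\tau}|\la G,\pi^N_t-\pi_s^N\ra|>\delta\}$ is $z$-negligible for small $\tau$.
\end{lemma}

\begin{proof}
For $H\in C_c^\infty([0,T]\times\R^d)$, the process
\begin{equation}\label{expmart}
\exp N^d\Big\{\la H_t,\pi^N_t\ra-\la H_0,\pi^N_0\ra-\int_0^t\big(\la\partial_sH,\pi^N_s\ra+\la\mathcal A_NH_s,\Lambda_s^N\ra\big)ds\Big\}
\end{equation}
is a martingale. Here $\mathcal A_NH(x)=N^2\sum_{|e|=1}(e^{H(x+e/N)-H(x)}-1)$, which converges uniformly to $\Delta H+|\nabla H|^2$. Take $H=\pm\theta G$, so that $|\mathcal A_NH|\le C_\theta1_K$. Divide $[0,T]$ into equal intervals $I$. If these are short enough, Lemma \ref{UI} gives $C_\theta\Lambda^N(I\times K)\le1$ for all $I$, outside a $z$-negligible event. By Doob's inequality, the probability that this holds and $\la G,\pi^N\ra$ moves by more than $\delta/3$ from its value at the start of $I$ is at most $2e^{-N^d(\theta\delta/3-1)}$. Taking $\theta$ large proves the second claim.

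This modulus of continuity and the compact containment of Lemma \ref{mass} form the standard criterion for exponential tightness of $\pi^N$ \cite[Chapter 4]{FK}. Exponential tightness of $\Lambda^N$ follows from Lemma \ref{UI}.
\end{proof}

Assume (H1) or (H2) until Section \ref{secfrozen}. An exponentially tight sequence in a Polish space satisfies a large deviation principle, with a good rate function, along a subsequence of any given subsequence \cite[Theorem 3.7]{FK}. \emph{Fix such a subsequence for $\omega^N$, with rate function $J$.} By the contraction principle, Theorem \ref{main} follows once we show that
\begin{equation}\label{goal}
J(\pi,\Lambda)=\cI(\pi)\ \text{ if }\Lambda=\phi\,dx\,dt,\qquad J(\pi,\Lambda)=\infty\ \text{ otherwise.}
\end{equation}
By Lemma \ref{tight}, $J$ is infinite unless $\pi$ is continuous. The lower bound for $J$ has the following consequence, for any functional $\mathcal F$ which is continuous at $\omega$:
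\begin{equation}\label{princ}
\text{if }\{\mathcal F(\omega^N)>a\}\text{ is $z$-negligible and }J(\omega)<z,\text{ then }\mathcal F(\omega)\le a.
\end{equation}

\begin{proposition}\label{structure}
Let $c<\infty$. If $J(\pi,\Lambda)\le c$, then $\Lambda=\phi\,dx\,dt$, $\|\nabla u\|_2^2\le c$, and Definition \ref{weak}(c) holds. Moreover, for every $K$,
\begin{equation}\label{unif}
\lim_{M\to\infty}\limsup_{\eps\to0}\sup_{\{J\le c\}}\|\phi-\Phi_M(\pi^\eps)\|_{L^1(K_T)}=0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The jump rate.} Fix $\delta>0$. By Theorem \ref{supex} and \eqref{princ}, for large $M$ and $\eps\le\eps_0(M)$,
\begin{equation}\label{ident}
\Big|\int G\,d\Lambda^\eps-\iint G\,\Phi_M(\pi^\eps)\Big|\le\delta
\end{equation}
on $\{J\le c\}$, for every continuous $G$ supported in $K_T$ with $|G|\le1$. Take $G\ge0$ and let $\eps\to0$, $M\to\infty$ and $\delta\to0$, in that order. This gives $\Lambda=\phi\,dx\,dt$.

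\emph{Step 2: Entropy dissipation.} This step follows \cite[Lemma 4.2]{FGH}. For a smooth compactly supported vector field $X$, write $\lambda_x=\lambda(\eta(x))$ and
\[
V_t=N^{-d}\sum_{x,i}\Big[N(\lambda_{x+e_i}-\lambda_x)X_i(t,\tfrac xN)-\tfrac12(\lambda_{x+e_i}+\lambda_x)X_i(t,\tfrac xN)^2\Big].
\]
For $a,b\ge0$ we have $N(a-b)X_i-\frac12(a+b)X_i^2\le N^2(\sqrt a-\sqrt b)^2$. Since $\E_f\lambda_x=\E_\nu U_x^2$, the triangle inequality in $L^2(\nu)$ gives $\E_fV_t\le\cE(f)$. Summation by parts gives $\int V_t\,dt=-\int(\nabla\cdot X+|X|^2)\,d\Lambda^N+O(N^{-1})\Lambda^N(K_T)$. By \eqref{FK}, Lemma \ref{UI} and \eqref{princ}, it follows that $-\iint\phi(\nabla\cdot X+|X|^2)\le c$ for all $X$. By Riesz' theorem, $\nabla\phi=2uq$ with $\|q\|_2^2\le c$. Thus $|\nabla\sqrt{\phi+\alpha}|\le|q|$ for $\alpha>0$, and $\|\nabla u\|_2^2\le c$.

In particular $\|\phi^\eps-\phi\|_{L^1(K_T)}\le C\eps\sqrt c\,\Lambda(K'_T)^{1/2}$. The last factor is bounded on the compact set $\{J\le c\}$, so \eqref{ident} implies \eqref{unif}.

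\emph{Step 3: The singular part.} Lemma \ref{mass}, \eqref{princ} and \eqref{dual} give $\cH(\pi_t)\le c$ for all $t$. Under (H1) this forces $\pi_t^s=0$.

Under (H2), for each $\delta>0$ we have $(k-1)\lambda(k)\ge(\phi_c-\delta)k-C_\delta$, and hence $(\phi_c-\delta-p(\lambda))p(\iota)-C_\delta\le D_\infty(p)$. For continuous, compactly supported $G\ge0$ set
\[
\mathcal F_\eps(\pi,\Lambda)=\iint G\,\big[(\phi_c-\delta)\pi^\eps-C_\delta\big]-\int G\,\pi^\eps\,d\Lambda^\eps.
\]
The last term integrates a continuous, compactly supported kernel against $\pi_t(dx')\Lambda(dt,dx)$. So $\mathcal F_\eps$ is continuous wherever $\pi$ is a continuous path. Also $\mathcal F_\eps(\omega^N)\le\iint G|D_\infty(p^y_t)|+o(1)\sup_t\pi_t^N(K')$. Lemmas \ref{mass} and \ref{loceq}, with \eqref{princ}, give $\limsup_{\eps\to0}\mathcal F_\eps(\pi,\Lambda)\le0$. For almost every $t$, $\phi_t$ is bounded and continuous, so we obtain $(\phi_c-\delta-\phi_t)\pi_t\le C_\delta\,dx$. Take singular parts and let $\delta\to0$.
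\end{proof}

For $H\in C_c^\infty([0,T]\times\R^d)$, define the continuous functional
\[
\ell_H(\pi,\Lambda)=\la H_T,\pi_T\ra-\la H_0,\pi_0\ra-\int_0^T\la\partial_tH,\pi_t\ra\,dt-\int\Delta H\,d\Lambda.
\]
For continuous $\pi$, Definition \ref{weak}(b) says that $\ell_H(\pi,\phi)=\iint ug\cdot\nabla H$ for all $H$.

\begin{proposition}\label{upper}
If $J(\pi,\Lambda)<\infty$, then $\cI(\pi)\le J(\pi,\Lambda)$.
\end{proposition}

\begin{proof}
Multiply \eqref{expmart} by $\exp(N^d\la G,\pi^N_0\ra-\sum_x\Gamma(G(x/N)))$, with $G$ as in \eqref{dual}. The product has mean one. Chebyshev's inequality, Lemma \ref{UI} and \eqref{princ} give
\[
\la G,\pi_0\ra-\int\Gamma(G)+\ell_H(\pi,\phi)-\|u\nabla H\|_2^2\le J(\pi,\Lambda).
\]
Put $c=J(\pi,\Lambda)-\cH(\pi_0)$. Optimising over $G$ and over multiples of $H$ gives $c\ge0$ and $|\ell_H|\le2\sqrt c\,\|u\nabla H\|_2$. Riesz' theorem provides $g$ with $\ell_H=\iint ug\cdot\nabla H$ and $\frac14\|g\|_2^2\le c$. By Proposition \ref{structure}, $\pi$ is a weak solution with control $g$.
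\end{proof}

\section{Weak Solutions from the Particle System}\label{lower}

We now tilt the dynamics by a field normalised by the empirical jump rate. The cost of this tilt has a deterministic bound, however fast $\lambda$ grows.

\begin{proposition}\label{exist}
If $\cH(\mu)<\infty$ and $g\in L^2$, there is a weak solution $\pi$ with control $g$ and $\pi_0=\mu$ such that $J(\pi,\phi)\le c:=\cH(\mu)+\frac14\|g\|_2^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: Reduction.} For $\omega=(\pi,\Lambda)$ and a function $\psi\ge0$, let
\[
\mathcal R_H(\omega,\psi)=\Big|\ell_H(\omega)-\iint\psi^{1/2}g\cdot\nabla H\Big|+|\la H_0,\pi_0-\mu\ra|.
\]
If $H$ is supported in $K_T$, changing $\psi$ by $\delta^2$ in $L^1(K_T)$ changes $\mathcal R_H$ by at most $C\delta$. So, by \eqref{unif}, $\omega\mapsto\mathcal R_H(\omega,\phi)$ is continuous on the compact set $\{J\le c\}$. We seek a common zero of these functions. By compactness, it suffices to fix finitely many $H$ and, for each $\delta>0$, to find a point where all of them are at most $C\delta$. Constants may depend on $g$ and on these $H$, but not on $\delta$.

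Choose $A\ge1$ so that $\{\Lambda^N(K'_T)>A\}$ is $(c+1)$-negligible. Then choose $M$ and $\eps\le\delta/\sqrt A$ so that Theorem \ref{supex} holds with parameters $\delta^2$ and $c+1$, and the supremum in \eqref{unif} is at most $\delta^2$. Let $\mathcal B_N$ be the union of these two negligible events. Below, $n=n_N\to\infty$ sufficiently slowly.

\emph{Step 2: The initial law.} For each $r\ge0$ there are laws on $\N$ with mean $r$ whose entropy relative to $m_{\phi_*}$ is arbitrarily close to $h(r)$. If $r<\rho_c$, take $m_{\Phi(r)}$. Otherwise (H2) holds, and we take the mixture of $m_\phi$ and $\delta_k$ with mean $r$. By convexity, its entropy is at most $h(R(\phi))+\theta_c(r-R(\phi))+o(1)$ as $k\to\infty$, and this tends to $h(r)$ as $\phi\uparrow\phi_c$.

Divide $[-n,n)^d$ into cubes $Q$ of side $1/n$. At the sites of $NQ$ use such a law, with $r=n^d\mu(Q)$ and accuracy $n^{-d-1}$. At all other sites use $m_{\phi_*}$. Under the product $\nu_N$ of these laws, $\pi^N_0\to\mu$ in probability. By Jensen's inequality, $\limsup N^{-d}\Ent(\nu_N|\nu)\le\cH(\mu)$.

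\emph{Step 3: The dynamics.} Let $g_n=g1\{|g|\le n,|y|\le n\}$ and
\[
E_t(x)=\frac1{2\eps^d}\int_{\{y:\,x\in B_y\}}\frac{g_n(t,y)}{(\Lambda_t^{N,\eps}(y)+1/n)^{1/2}}\,dy.
\]
Then $|E|\le n^{3/2}=o(N)$. Let $\Q_N$ be the law of the process started from $\nu_N$ in which a jump from $x$ to $x+e$ has rate $N^2\lambda(\eta(x))(1+e\cdot E_t(x)/N)$. By Jensen's inequality,
\[
N^{-d}\sum_x\lambda(\eta(x))|E_t(x)|^2\le\frac14\int\frac{|g_n|^2\,\Lambda^{N,\eps}_t}{\Lambda_t^{N,\eps}+1/n}\,dy\le\frac14\|g_t\|_2^2.
\]
Girsanov's formula and $(1+s)\log(1+s)-s\sim s^2/2$ now give $\Ent(\Q_N|\PP)\le(c+o(1))N^d$.

Let $\Delta_N$ and $\nabla_N$ be the discrete Laplacian and the centred discrete gradient. Under $\Q_N$,
\begin{equation}\label{dynkin}
\la H_t,\pi^N_t\ra-\la H_0,\pi^N_0\ra-\int_0^t\big(\la\partial_sH,\pi^N_s\ra+\la\Delta_NH+2E\cdot\nabla_NH,\Lambda^N_s\ra\big)ds
\end{equation}
is a local martingale with bracket at most $CN^{-d}\Lambda^N(K'_T)$. By Lemma \ref{UI} and \eqref{entineq}, $\Lambda^N(K_T')$ is tight under $\Q_N$. So \eqref{dynkin} tends to zero in $\Q_N$-probability. Let $\mathcal G_N$ be the event that its value at time $T$ and $\la H_0,\pi_0^N-\mu\ra$ are both at most $\delta$ in modulus, for each of our $H$. Then $\Q_N(\mathcal G_N)\to1$, and \eqref{entineq} gives $\PP(\mathcal G_N)\ge e^{-(c+o(1))N^d}$. The same bound holds for $\mathcal G_N\setminus\mathcal B_N$.

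\emph{Step 4: Conclusion.} By the definition of $E$,
\[
\int_0^T\la2E\cdot\nabla_NH,\Lambda_t^N\ra\,dt=\iint\frac{g_n\cdot(\nabla_NH\,\Lambda^N_t)^\eps}{(\Lambda^{N,\eps}_t+1/n)^{1/2}}.
\]
For large $N$ we have $|(\nabla_NH\,\Lambda_t^N)^\eps-\nabla H\,\Lambda_t^{N,\eps}|\le C\eps\Lambda^{N,\eps}_t$. Outside $\mathcal B_N$, the display therefore differs from $\iint(\Lambda^{N,\eps})^{1/2}g\cdot\nabla H$ by at most $C\eps\sqrt A+o(1)$. Hence, on $\mathcal G_N\setminus\mathcal B_N$, the point $\omega^N$ lies in the closed set where $\mathcal R_H(\omega,\Phi_M(\pi^\eps))\le C\delta$ for each of our $H$. By the upper bound and the goodness of $J$, this set meets $\{J\le c\}$. At a point of the intersection, $\mathcal R_H(\omega,\phi)\le C\delta$ by the choice of $M$ and $\eps$.
\end{proof}

\section{Renormalisation and Uniqueness for the Skeleton Equation}\label{unique}

In this section we assume (H1). We use only that $\Phi$ is a $C^2$ bijection of $[0,\infty)$ with $\Phi'>0$.

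\begin{theorem}\label{contraction}
Let $\rho^1,\rho^2$ be weak solutions with the same control, whose initial data have uniformly bounded mass on unit cubes. Then $\|\rho_t^1-\rho^2_t\|_1\le\|\rho^1_0-\rho_0^2\|_1$ for all $t\le T$.
\end{theorem}

\subsection{The Chain Rule}
A weak solution satisfies $\partial_t\rho+\nabla\cdot(uF)=0$, where $F=g-2\nabla u\in L^2$. The next lemma combines the exponential mollification of Landes \cite{Lan} with a convexity argument in the spirit of Alt and Luckhaus \cite{AL}. The additional difficulty here is that the flux $uF$ is only locally integrable.

\begin{lemma}\label{chain}
Let $\psi$ be smooth and nondecreasing on $[0,\infty)$, with $\psi'=0$ on $[M,\infty)$. Let $\beta(r)=\int_0^r\psi(\Phi(s))\,ds$. For every weak solution, every $\chi\in C_c^\infty(\R^d)$ and every $t\le T$,
\begin{equation}\label{chaineq}
\int\chi\beta(\rho_t)-\int\chi\beta(\rho_0)=\int_0^t\!\!\int uF\cdot\nabla(\chi\psi(\phi)).
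\end{equation}
\end{lemma}

\begin{proof}
We may assume $\chi\ge0$. It suffices to prove ``$\ge$''. Indeed, $s\mapsto\rho_{t-s}$ solves the continuity equation with $-F$ in place of $F$, and this gives the opposite inequality.

\emph{Step 1: The mollification.} Let $\tilde u=\chi_1u$, where $\chi_1\ge0$ is a smooth compactly supported cutoff equal to $1$ near the support of $\chi$. Put $a=\tilde u*\kappa_\eps$. Let $z_0>0$ be smooth, and constant outside a compact set. For $\tau>0$, let $z$ solve
\[
\tau\partial_tz=a^2-z,\qquad z|_{t=0}=z_0,
\]
and set $v=\sqrt z$. Then $z$ is positive, smooth in $x$ and absolutely continuous in $t$. As $\eps,\tau\to0$, $z\to\tilde u^2$ in $L^1_{\rm loc}$. We claim that
\begin{equation}\label{logconv}
\tilde u\,\nabla\log v\to\nabla\tilde u\quad\text{in }L^2([0,T]\times\R^d).
\end{equation}
Differentiating $2\tau\partial_tv=a^2/v-v$ in space gives
\begin{equation}\label{fisherid}
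\tau\partial_t|\nabla v|^2=|\nabla a|^2-|\nabla v|^2-|\nabla a-a\nabla\log v|^2.
\end{equation}
Integrating in time and then in space,
\[
\|\nabla a-a\nabla\log v\|_2^2\le\|\nabla\tilde u\|_2^2-\|\nabla v\|_2^2+\tau\int|\nabla\sqrt{z_0}|^2.
\]
Since $v\to\tilde u$ in $L^2_{\rm loc}$, lower semicontinuity gives $\liminf\|\nabla v\|_2\ge\|\nabla\tilde u\|_2$. Hence $a\nabla\log v\to\nabla\tilde u$ in $L^2$.

To replace $a$ by $\tilde u$, note that $|\nabla a|\le a/\eps$ by the choice of $\kappa$. As $z$ is a convex combination of $z_0$ and the functions $a_s^2$, we get $|\nabla\log v|\le1/\eps$ for small $\eps$. Since $\kappa$ is even and $\tilde u\in L^2_tH^1_x$, Plancherel's theorem gives $(\tilde u-a)/\eps\to0$ in $L^2$. This proves \eqref{logconv}.

The function $z\mapsto z\psi'(z)$ is bounded and continuous, so \eqref{logconv} yields
\begin{equation}\label{testconv}
u\nabla(\chi\psi(z))=2\chi\,z\psi'(z)\,u\nabla\log v+u\psi(z)\nabla\chi\ \longrightarrow\ u\nabla(\chi\psi(\phi))\quad\text{in }L^2.
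\end{equation}

\emph{Step 2: Convexity.} Let $\beta_z(r)=\beta(R(z))+\psi(z)(r-R(z))$ be the tangent to the convex function $\beta$ at $R(z)$. Then $\beta_z\le\beta$ and $\partial_z\beta_z(r)=\psi'(z)(r-R(z))$. The function $\chi\psi(z)$ belongs to $W^{1,1}_tC^1_x$ and has compact support, so it is an admissible test function. We obtain
\[
\int\chi\beta(\rho_t)-\int\chi\beta_{z_0}(\rho_0)\ge\int_0^t\!\!\int uF\cdot\nabla(\chi\psi(z))+\frac1\tau\int_0^t\!\!\int\chi\psi'(z)(\rho-R(z))(a^2-z).
\]
The numbers $\rho-R(z)$ and $\phi-z$ have the same sign. For $z\le M$, it follows that
\[
(\rho-R(z))(a^2-z)\ge-\rho\min\{M,|a^2-\phi|\}-R(M)|a^2-\phi|.
\]
The right side does not depend on $\tau$, and tends to zero in $L^1([0,T]\times\operatorname{supp}\chi)$ as $\eps\to0$. Let $\eps\to0$ and then $\tau\to0$, using \eqref{testconv}. Finally let $z_0\to\Phi(\rho_0)$ almost everywhere on the support of $\chi$. Dominated convergence applies, because $|\beta_z(r)|\le C(1+r)$.
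\end{proof}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem \ref{contraction}]
\emph{Step 1: Renormalisation.} Let $\zeta(z)=(1-z/M)_+$ and $\beta(r)=\int_0^r\zeta(\Phi(s))\,ds$. Identity \eqref{chaineq} extends to $\psi=-\zeta$ by approximation, since $\nabla u=0$ almost everywhere on $\{\phi=M\}$. Thus $w^i=\beta(\rho^i)$ is bounded, lies in $L^2_tH^1_{\rm loc}$, and solves
\[
\partial_tw^i=\nabla\cdot X^i+f^i,\qquad X^i=\zeta(\phi^i)(\nabla\phi^i-u^ig),\qquad f^i=-\frac{2\phi^i}M1_{\phi^i<M}\,F^i\cdot\nabla u^i.
\]
The equation holds in integrated form for every $t$, with initial value $\beta(\rho_0^i)$. By dominated convergence, $f^i\to0$ in $L^1$ as $M\to\infty$.

Write $X^i=A(w^i)\nabla w^i-B(w^i)g$, where $A(\beta(r))=\Phi'(r)$ and $B(\beta(r))=\zeta(\Phi(r))\Phi^{1/2}(r)$ for $r\le R(M)$. On this interval, $\beta'(r)\ge c(R(M)-r)$. So $\beta^{-1}$ is $\frac12$-H\"older, and Lipschitz away from the upper endpoint. The function $\Phi^{1/2}$ is $\frac12$-H\"older there, and Lipschitz away from $0$. Hence $A$ and $B$ are $\frac12$-H\"older, and $A\ge c_M>0$. With $W=w^1-w^2$, this gives
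\[
X^1-X^2=A(w^1)\nabla W+Y,\qquad|Y|^2\le C_M|W|\,(|\nabla w^2|^2+|g|^2).
\]

\emph{Step 2: A local inequality.} Let $P_\delta(s)=\sqrt{s^2+\delta^2}$ and $0\le\chi\in C_c^\infty$. Since $W$ is bounded and $\nabla W,X^i\in L^2_{\rm loc}$, mollification in space justifies testing the equation for $W$ with $\chi P_\delta'(W)$. By Young's inequality,
\[
-P_\delta''(W)\nabla W\cdot(X^1-X^2)\le C_M|W|P_\delta''(W)(|\nabla w^2|^2+|g|^2).
\]
Here $|s|P_\delta''(s)\le1$, and this quantity tends to zero pointwise. Letting $\delta\to0$,
\[
\int\chi|W_t|\le\int\chi|W_0|-\int_0^t\!\!\int\operatorname{sgn}(W)(X^1-X^2)\cdot\nabla\chi+\iint\chi(|f^1|+|f^2|).
\]
Letting $M\to\infty$ and integrating by parts,
\begin{equation}\label{kato}
\int\chi|\rho^1_t-\rho_t^2|\le\int\chi|\rho^1_0-\rho_0^2|+\int_0^t\!\!\int\big(|\phi^1-\phi^2|\Delta\chi+|u^1-u^2|\,g\cdot\nabla\chi\big).
\end{equation}

\emph{Step 3: Behaviour at spatial infinity.} We drop the index $i$. Let $Q$ range over the unit lattice cubes, and let $3Q$ be the concentric cube of side $3$. If $\int_Q\rho_t\le b$, then $u_t\le u_b:=\Phi^{1/2}(2b)$ on at least half of $Q$. Poincar\'e's inequality then gives
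\begin{equation}\label{locpoinc}
\|(u_t-u_b)_+\|_{L^2(3Q)}\le C\|\nabla u_t\|_{L^2(3Q)}.
\end{equation}
Let $y_Q(t)=\int\chi_Q\rho_t$, where $1_Q\le\chi_Q\le1_{3Q}$ are translates of one smooth function. Put $b=1+\sup_Qy_Q(0)$. Until $y_Q$ reaches $b$, the equation and \eqref{locpoinc} give
\[
y_Q(t)\le y_Q(0)+C\big(u_b\sqrt T+\|\nabla u\|_2\big)\|F\|_{L^2([0,T]\times3Q)}.
\]
The last term is less than $1$ for all but finitely many $Q$, and for those $Q$ the function $y_Q$ never reaches $b$. The finitely many other $y_Q$ are continuous, hence bounded. After increasing $b$, \eqref{locpoinc} thus holds for all $t$ and $Q$. Summing its square, we find $(\phi-2u_b^2)_+\le2(u-u_b)_+^2\in L^1([0,T]\times\R^d)$.

\emph{Step 4: Conclusion.} By Step 3 and the local Lipschitz continuity of $\Phi$,
\[
|u^1-u^2|^2\le|\phi^1-\phi^2|\le C|\rho^1-\rho^2|+e,\qquad\text{for some }e\in L^1([0,T]\times\R^d).
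\]
The bounds of Step 3 also extend \eqref{kato} to $\chi=\kappa(\cdot/n)/\kappa(0)$, for which $|\nabla\chi|+|\Delta\chi|\le C\chi/n$. The bounded function $y(t)=\int\chi|\rho_t^1-\rho_t^2|$ therefore satisfies
\[
y(t)\le y(0)+\frac Cn\Big(\int_0^ty+\|e\|_1+\|g\|_2^2\Big).
\]
Apply Gronwall's lemma and let $n\to\infty$.
\end{proof}

\begin{remark}
Weak solutions are strongly continuous in $L^1_{\rm loc}$, as is required in \cite{FGH}. Indeed, $w=\beta(\rho)$ from Step 1 is weakly continuous, and testing with $\chi w$ shows that $\int\chi w_t^2$ is continuous. So $w$ is continuous in $L^2_{\rm loc}$. By Dini's theorem, $\int\chi(\rho_t-w_t)\to0$ uniformly in $t$ as $M\to\infty$.
\end{remark}

\section{Identification of the Rate Function}\label{equiv}

\subsection{Bounded Rates in Dimension One}
Assume (H2), and write $S=\Phi^{1/2}$ and $u_*=S(\gamma)$. Let $\pi$ be a weak solution with $\cH(\pi_0)<\infty$. Since $u$ is bounded, the current $j=u(g-2\partial_xu)$ belongs to $L^2$, and $\partial_t\pi+\partial_xj=0$. Since $h(r)\ge c\min\{|r-\gamma|,|r-\gamma|^2\}$, the measure $\pi_0-\gamma$ is the sum of an $L^2$ function and a finite measure. Hence $\pi-\gamma\in H^1_tH^{-1}_x$. In particular, the mass of $\pi_t$ on unit intervals is uniformly bounded.

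For a cutoff $0\le\chi\le1$, the Lipschitz continuity of $\Phi$ and Definition \ref{weak}(c) give
\[
c\int\chi(u_t-u_*)^2\le\la\chi(u_t-u_*),\pi_t-\gamma\ra\le C\|\chi(u_t-u_*)\|_{H^1}.
\]
Letting $\chi\uparrow1$ with $\|\chi'\|_2\le1$, we find that $u-u_*\in L^2_tH^1_x$. For two such solutions, with any controls, the same two facts give, for almost every $t$,
\begin{equation}\label{mono}
\la\phi-\bar\phi,\pi-\bar\pi\ra\ge c\int|\phi-\bar\phi|^2,\qquad\la u-\bar u,\pi-\bar\pi\ra\ge c\int|u-\bar u|^3.
\end{equation}

\begin{lemma}\label{wsu}
Let $\pi,\bar\pi$ be weak solutions with the same control $g$ and the same initial datum of finite entropy. If $g=0$, or if $g\in L^2_tL^\infty_x$ and $\inf\bar u>0$, then $\pi=\bar\pi$.
\end{lemma}

\begin{proof}
The function $W_t=\int_0^t(\bar j-j)\,ds\in L^2$ satisfies $\partial_xW=\pi-\bar\pi$. By \eqref{mono} and $|u-\bar u|\le|\phi-\bar\phi|/\bar u$,
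\[
\frac12\frac d{dt}\|W_t\|_2^2=-\la\phi-\bar\phi,\pi-\bar\pi\ra-\int W(u-\bar u)g\le C\|g_t\|_\infty^2\|W_t\|_2^2.
\]
Gronwall's lemma gives $W=0$.
\end{proof}

We reduce to this situation by means of the resolvent of $r\mapsto-\partial_x^2S(r)$.

\begin{proposition}\label{approx}
Let $\pi$ be a weak solution with control $g$ and $\cH(\pi_0)<\infty$. There are weak solutions $r_\eps$, each bounded away from zero, with controls $g_\eps\in L^2\cap L_t^2L^\infty_x$, such that $\cH(r_\eps(0))\le\cH(\pi_0)$ and, as $\eps\to0$,
\[
(r_\eps,\Phi(r_\eps))\to(\pi,\phi)\ \text{ in }\DD\times\mathcal M_T,\qquad g_\eps\to g1_{u>0}\ \text{ in }L^2.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Construction.} Let $\mu_t=\pi_t*\kappa_\delta$. Since $\pi-\gamma\in L^2_tH^{-1}_x$, Plancherel's theorem lets us choose $\delta\le\eps$ so that $\mu-\pi=\partial_x\xi$ with $\|\xi\|_{L^2_{t,x}}\le\eps^2$. The function $\mu$ is positive, and $\mu-\gamma\in H^1_tH^1_x$. It is therefore continuous and tends to $\gamma$ at infinity, uniformly in $t$. So it takes values in a compact interval $I\subset(0,\infty)$ containing $\gamma$.

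For $\alpha>0$, choose a smooth function $\tilde S$ on $\R$, affine near $\pm\infty$, with $\tilde S'>0$ and $\tilde S(\gamma)=u_*$, such that
\[
\tilde S'\ge S'\quad\text{and}\quad|\tilde S-S|\le\alpha(\tilde S-u_*)^2\qquad\text{on }I.
\]
If $\rho_c\notin I$, we can take $\tilde S=S$ on $I$. Otherwise, follow $S$ until just before $\rho_c$, and let the slope fall to a very small positive value just after $\rho_c$. In both cases $\sup\tilde S'$ can be kept bounded independently of $\alpha$. For each $t$, define $r=r_\eps$ by
\begin{equation}\label{resolvent}
r-\eps\,\partial_x^2v=\mu_t,\qquad v=\tilde S(r)-u_*.
\end{equation}
The map $v\mapsto\tilde S^{-1}(u_*+v)-\gamma-\eps\partial_x^2v$ is strongly monotone and Lipschitz from $H^1$ to $H^{-1}$, hence bijective. It restricts to a $C^1$ bijection $H^2\to L^2$, whose derivative has a uniformly bounded inverse. So \eqref{resolvent} has a solution $v\in H^1_tH^2_x$. By the maximum principle, $r$ takes values in $I$.

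Testing \eqref{resolvent} with $v$ bounds $\sup_t\|v_t\|_{H^1}$ independently of $\alpha$. Since $\int v^2\,d(r+\pi_t)\le C\|v\|^2_{H^1}$, we may fix $\alpha$ so that
\begin{equation}\label{alphachoice}
\int_0^T\la|\tilde S-S|(r),\,r+\pi_t\ra\,dt\le\eps^2.
\end{equation}
We have $\partial_tr+\partial_xk=0$, where $k=j*\kappa_\delta-\eps\partial_t\partial_xv\in L^2_tH^1_x$. Thus $r$ is a weak solution with control
\[
g_\eps=k/S(r)+2\partial_xS(r)\in L^2\cap L^2_tL^\infty_x.
\]
For small $\alpha$ we may also assume $|v|\le\sqrt{\phi_c}+1$. As $\eps\to0$, it follows that $r_t\to\pi_t$ vaguely, uniformly in $t$, and that $k\to j$ in distributions. At time zero, convexity gives
\[
\cH(\pi_0)-\cH(r)\ge\cH(\mu_0)-\cH(r)\ge\int h'(r)(\mu_0-r)=\eps\int h''(r)\tilde S'(r)|\partial_xr|^2\ge0.
\]

\emph{Step 2: The entropy dissipation.} Pair $r-\pi=\partial_x\xi+\eps\partial_x^2v$ with $\tilde S(r)-u$, integrate in time and divide by $\eps$. By \eqref{mono} and \eqref{alphachoice},
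\[
\frac c\eps\|S(r)-u\|_3^3+\iint\partial_xv\,(\partial_xv-\partial_xu)\le\eps\|\partial_xv-\partial_xu\|_2+\eps.
\]
Hence $\limsup\|\partial_xv\|_2\le\|\partial_xu\|_2$, and $S(r)\to u$ in $L^3$. In particular $\Phi(r)\to\phi$ in $\mathcal M_T$. Since $|\partial_xS(r)|\le|\partial_xv|$, weak convergence and the norm bound give $\partial_xS(r)\to\partial_xu$ in $L^2$.

\emph{Step 3: The current.} Fix a smooth concave function $\Theta$ with $\Theta(0)=0$ and $\Theta=1$ on $[\gamma,\infty)$. Then $\Theta^{1/2}=b(S)S$ for a continuous function $b>0$ on $[0,\sqrt{\phi_c}]$. Put $a=\tilde S'(r)$ and $\vartheta=\Theta(r)$. From $\partial_tv=-a\partial_xk$, and from \eqref{resolvent} and concavity,
\[
k-\eps\partial_x(a\partial_xk)=j*\kappa_\delta,\qquad
\vartheta-\eps\partial_x(a\partial_x\vartheta)\ge\Theta(r)+\Theta'(r)(\mu-r)\ge\Theta(\mu).
\]
As in Picone's identity, set $q=k/\vartheta$, test the first relation with $2q$ and the second with $q^2$, and subtract. This gives
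\[
\int\frac{k^2}\vartheta+2\eps\int a\vartheta|\partial_xq|^2\le\int\big(2q\,(j*\kappa_\delta)-\Theta(\mu)q^2\big)\le\int\frac{(j*\kappa_\delta)^2}{\Theta(\mu)}\le\int_{\{\rho>0\}}\frac{j^2}{\Theta(\rho)}.
\]
The last step uses $\Theta(\mu)\ge\Theta(\rho)*\kappa_\delta$ and Cauchy--Schwarz.

Let $y_\eps=k/\Theta(r)^{1/2}$ and $y=1_{\rho>0}\,j/\Theta(\rho)^{1/2}\in L^2$. We have shown that $\|y_\eps\|_2\le\|y\|_2$. By Step 2, $\Theta(r)\to\Theta(\rho)$ boundedly and in measure. Since $k\to j$, every weak limit point of $y_\eps$ equals $y$ on $\{\rho>0\}$. So $\iint y_\eps y\to\|y\|_2^2$, and $y_\eps\to y$ in $L^2$. Therefore $k/S(r)=b(S(r))y_\eps\to1_{u>0}\,j/u$ in $L^2$. With Step 2, this gives $g_\eps\to g1_{u>0}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Propositions \ref{structure} and \ref{upper}, \eqref{goal} follows if we show that
\begin{equation}\label{final}
J(\pi,\phi)\le\cH(\pi_0)+\tfrac14\|g\|_2^2
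\end{equation}
for every weak solution with control $g$ and $\cH(\pi_0)<\infty$. Proposition \ref{exist} provides a weak solution with the same data that satisfies \eqref{final}.

Under (H1), finite entropy bounds the mass of $\pi_0$ on unit cubes. By Theorem \ref{contraction}, that solution is $\pi$. Under (H2), the same argument with Lemma \ref{wsu} proves \eqref{final} for the paths $r_\eps$ of Proposition \ref{approx}. The lower semicontinuity of $J$ then gives \eqref{final} for $\pi$.\qed

\begin{corollary}\label{hydro}
Assume (H1) or (H2). Start the process on $[-L_N,L_N]^d$, where $L_N/N\to\infty$, from laws with entropy $O(N^d)$ relative to $\nu$. Suppose that $\pi^N_0\to\mu$ in probability. Then $\pi^N$ converges in probability to the unique weak solution with $g=0$ and $\pi_0=\mu$.
\end{corollary}

\begin{proof}
By \eqref{entineq} and the large deviation principle for $\omega^N$, its laws are tight, and their limit points are carried by $\{J<\infty\}$. The local martingales \eqref{dynkin}, with $E=0$, vanish in the limit. So the limit points are carried by weak solutions with $g=0$ and $\pi_0=\mu$. Apply Theorem \ref{contraction} or Lemma \ref{wsu}.
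\end{proof}

\section{Frozen Condensates}\label{secfrozen}

\begin{proof}[Proof of Theorem \ref{frozen}]
By approximation, it suffices to prove \eqref{frozenbd} for $\sigma=s\sum_{i=1}^n\delta_{y_i}$, with $s>0$ and distinct $y_i$. Let $x_i=\lfloor Ny_i\rfloor$. We first take $d\ge2$.

\emph{Step 1: A condensate on one site.} The numbers $c_k=\phi_c^k/\lambda(k)!$ satisfy $\limsup c_k^{1/k}=1$. Let $k_0\to\infty$ along a sequence attaining this limit, and take $N=\lfloor(k_0/s)^{1/d}\rfloor$. For small $\tau>0$, let $q$ be the law on $\N$ proportional to $c_ke^{-2\tau|k-k_0|}$. Its normalising constant is at least $c_{k_0}=e^{o(k_0)}$, and $c_k\le C_\alpha e^{\alpha k}$ for every $\alpha>0$. Consequently
\begin{equation}\label{qprop}
\sum_kq(k)\,|k/k_0-1|\to0,\qquad\Ent(q|m_{\phi_*})\le(\theta_c+o(1))k_0.
\end{equation}
Moreover $\lambda(k+1)q(k+1)/q(k)=\phi_ce^{\pm2\tau}$ for every $k$.

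\emph{Step 2: Its surroundings.} Choose a finitely supported $\xi:\Z^d\to[0,1]$ with $\xi(0)=1$. If $d=2$, recurrence allows us to require that its Dirichlet energy be at most $\tau^2$. Set
\[
a_x=\sqrt{\phi_*}+(e^{-\tau}\sqrt{\phi_c}-\sqrt{\phi_*})\sum_i\xi(x-x_i).
\]
Let $f\nu$ be the product measure with marginal $q$ at each $x_i$ and $m_{a_x^2}$ at every other site $x$. Define $U_x$ and $\cE(f)$ as in \eqref{dir}. Then $U_x=a_x\sqrt f$ away from the $x_i$, and $U_{x_i}=(a_{x_i}+O(\tau))\sqrt f$. Hence $\limsup\cE(f)\le Cn\tau^2$; for $d\ge3$ this follows from the factor $N^{2-d}$. Only boundedly many marginals differ from $m_{\phi_*}$. By \eqref{qprop}, therefore, $\pi^N\to\gamma\,dx+\sigma$ under $f\nu$, and $\Ent(f\nu|\nu)\le(\theta_cns+o(1))N^d$.

\emph{Step 3: The dynamics.} We use the change of measure of Donsker and Varadhan \cite{DV}. Let $\Q_N$ start from $f\nu$, and multiply the rate of each jump $\eta\to\eta'$ by $b=(f(\eta')/f(\eta))^{1/2}$. This process is stationary and reversible. In Girsanov's formula the cost of a jump is $b\log b-b+1$. The term $b\log b$ has mean zero by reversibility, and the remainder gives the Dirichlet form. Thus
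\[
\Ent(\Q_N|\PP)=\Ent(f\nu|\nu)+TN^d\cE(f).
\]
By Lemma \ref{tight} and \eqref{entineq}, $\pi^N$ is tight under $\Q_N$, with continuous limits. By stationarity, $\Q_N(\pi^N\in\mathcal U)\to1$. Applying \eqref{entineq} and letting $\tau\to0$ proves \eqref{frozenbd}.

\emph{Step 4: The one-dimensional example.} Here $1\le1/\lambda(k)!\le e^{O(\log^2k)}$, so $\phi_c=1$. Let $k_0$ run through the powers of $2$, and let $q$ be $m_{\phi_*}$ conditioned on $[k_0,\infty)$. Then \eqref{qprop} holds. Use $q$ at the $x_i$ and $m_{\phi_*}$ elsewhere, and suppress the jumps out of $x_i$ when $\eta(x_i)=k_0$. This process is stationary. The suppression adds at most $2nTN^2\lambda(k_0)=O(1)$ to the relative entropy, and we conclude as in Step 3.

\emph{Step 5: Failure of \eqref{rate}.} By \eqref{frozenbd}, any rate function for $\pi^N$ is at most $\theta_c\int\sigma$ at the constant path $\rho=\gamma+\sigma$. Take $0\le\sigma\in C_c^\infty$ with $\gamma+\sup\sigma<\rho_c$. Testing \eqref{sk} with $\log(\Phi(\rho)/\phi_*)$ shows that every control satisfies $\frac14\|g\|_2^2\ge T\int|\nabla\Phi^{1/2}(\rho)|^2\,dx$. By letting $\sigma$ oscillate rapidly, we can make this arbitrarily large while $\int\sigma$ stays bounded.
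\end{proof}

\end{document}
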